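\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,fullpage,booktabs,framed}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\bin}{\{0,1\}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\eq}{\mathsf{eq}}
\newcommand{\ck}{\mathsf{cksum}}
\newcommand{\sk}{\mathsf{sk}}
\newcommand{\wt}{\mathsf{wt}}
\newcommand{\jw}{\mathsf{jw}}
\newcommand{\Sh}{\mathsf{Sh}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\Seg}{\mathsf{Seg}}
\newcommand{\bd}{\mathsf{bd}}
\newcommand{\Batch}{\mathsf{Batch}}
\newcommand{\Merge}{\mathsf{Merge}}
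\newcommand{\Zero}{\mathsf{ZeroCheck}}
\newcommand{\Sample}{\mathsf{Sample}}
\newcommand{\cL}{\mathcal{L}}

\title{Doubly Efficient Proofs for Bounded Space\\ with a Quasi-Linear Prover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every computation of a random-access machine in time $T$ and space $S\ge n$ has an unconditionally sound interactive proof with prover time $T\cdot\polylog(T)$ and verifier time $S\cdot 2^{\sqrt{8\log(T/S)}}\cdot\polylog(T)$. The best previous protocol, due to Chen, Hong, Kalai, and Xi (2026), has prover time $\poly(T)$ and verifier time $S^2\cdot 2^{O(\sqrt{\log T})}$. Our prover can alternatively run in time $T^{1+o(1)}$ and space $S\cdot T^{o(1)}$.

We do not enlarge the range $T=n^{O(\log n)}$ in which the verifier runs in polynomial time. We do prove a limit on the technique: in a game that models verification by linear checksums and linear tests of single steps, the verifier needs $2^{\Omega(\sqrt{\log T})}$ of them.
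\end{abstract}

\tableofcontents

\section{Introduction}

An interactive proof \cite{GMR89,BM88} allows a weak verifier to check the work of a party it does not trust. When the purpose is to delegate a computation, both costs matter. Proving should cost little more than computing, and verifying should cost much less.

\paragraph{Interactive proofs.}
By the $\mathsf{IP}=\mathsf{PSPACE}$ theorem \cite{LFKN92,Sha92}, the cost of verification is governed by the space $S$ of a computation and hardly depends on its time $T$. The verifier can be made to run in time $\tO(n+S\log T)$ on inputs of length $n$; see \cite{CR23}. The prover in these protocols, however, takes time exponential in $S$ even when $T$ is far smaller.

\paragraph{Doubly efficient proofs.}
Goldwasser, Kalai, and Rothblum \cite{GKR15} asked for provers that run in time $\poly(T)$, and constructed them for computations of small depth. Reingold, Rothblum, and Rothblum \cite{RRR16} did so for computations of small space, with a $\poly(n)$ verifier for polynomial space and slightly superpolynomial time. Berger, Goyal, Hong, and Kalai \cite{BGHK25} reached $T=n^{O(\sqrt{\log n/\log\log n})}$.

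The strongest result to date is that of Chen, Hong, Kalai, and Xi \cite{CHKX26}. For Turing machines they obtain $2^{O(\sqrt{\log T})}$ rounds, verifier time $S^2\cdot2^{O(\sqrt{\log T})}$, and prover time $\poly(T,S)$, which covers $T=n^{O(\log n)}$. Two polynomial losses remain. The prover is polynomially slower than the computation, and the bound on the verifier is useless once $S\ge\sqrt T$.

\subsection{Our Results}

We remove both losses, and we do so for random-access machines (RAMs).

\begin{theorem}[Quasi-Linear Prover, Informal]\label{thm:inf}
Every language decided by a RAM in time $T$ and space $S$, where $n\le S\le T$, has an interactive proof with prover time $T\cdot\polylog(T)$ and verifier time $S\cdot2^{\sqrt{8\log(T/S)}}\cdot\polylog(T)$.
\end{theorem}

\begin{center}
\begin{tabular}{lll}
\toprule
 & Prover time & Verifier time\\
\midrule
\cite{RRR16}, constant $\delta>0$ & $T^{1+\delta}\cdot\poly(S)$ & $T^{\delta}\cdot\poly(S)$\\
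\cite{CHKX26} & $\poly(T,S)$ & $S^2\cdot2^{O(\sqrt{\log T})}$\\
This work & $T\cdot\polylog(T)$ & $S\cdot2^{\sqrt{8\log(T/S)}}\cdot\polylog(T)$\\
\bottomrule
\end{tabular}
\end{center}

Our round and communication bounds also imply those of \cite{CHKX26}. (The protocol of \cite{RRR16} keeps the advantage of constantly many rounds.) Verification is now faster than recomputation for all $S\le T/\polylog(T)$.

Theorem~\ref{thm:inf} falls short of a polynomial verifier for $T=n^{\omega(\log n)}$, and that problem remains open. Our second result concerns the reason. Our protocol examines the computation in two ways only: it asks for linear combinations of configurations, and it tests linear combinations of single-step equations. We isolate these two operations in a game and prove a lower bound for it.

\begin{theorem}[A Limit on Linear Protocols, Informal]\label{thm:inf-lb}
A sound verifier that makes $C$ linear queries and tests, chosen independently of the computation, needs $2^{\Omega(\log T/\log C)}$ rounds. In particular $C\ge2^{\Omega(\sqrt{\log T})}$, so $C=\poly(n)$ forces $T\le n^{O(\log n)}$.
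\end{theorem}

This is a statement about the game of Appendix~\ref{app:lb}. It is not a lower bound for general interactive proofs.

\subsection{Additional Related Work}

The outer structure of our protocol is that of \cite{CHKX26}: send a checksum of the midpoints, recurse on shorter computations, sample rows, and recurse on fewer computations. The use of checksums to create distance goes back to \cite{RRR16,RRR18}.

Our row sampler is an interactive proof of proximity in the sense of \cite{RVW13}. Folding a table after a random rearrangement of one half is an idea of Rothblum and Rothblum \cite{RR20}, adapted to matrices in \cite{BGHK25}. Its analysis uses a standard proximity-gap argument \cite{AHIV17,BCIKS20}. Memory checking by sorting is also standard \cite{GS89,BCGT13}. What is new in the upper bound is a sampler whose costs are quasi-linear for both parties, the choice of parameters along the recursion, and the resulting analysis.

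Under cryptographic assumptions, computationally sound protocols achieve more. Holmgren and Rothblum \cite{HR18} obtain provers with nearly optimal time and space. Rothblum \cite{Rot26} obtains a verifier polylogarithmic in $T$ from one-way functions. We use no assumptions.

\section{Technical Overview}

\paragraph{The recursion.}
Suppose we must verify $k$ statements of the form ``$x$ leads to $y$ in $t$ steps''. Following \cite{CHKX26}, cut each computation into $\lambda$ segments and let $M$ be the table whose rows list the endpoints of the segments. The prover sends a checksum of $M$. At most one table $M^*$ within $d$ rows of $M$ has this checksum. A recursive call on the $k\lambda$ segments produces a claim that rules out $M^*$ if some statement was false. The true table is then far from everything the prover has said. A proof of proximity therefore yields a false claim about roughly $k/d$ rows, and we continue with those.

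\paragraph{A verifier linear in $S$.}
In \cite{CHKX26} the claims are circuits whose descriptions contain checksums. Their proof of proximity repeats the protocol of \cite{GKR15} on such a circuit, with a number of repetitions proportional to the row length. This gives the factor $S^2$.

In our protocol a recursive call returns a single claim: the value of one random combination of rows. All columns share the same coefficients. The sampler works directly on the checksum and this claim, so every operation of the verifier is quasi-linear in the row length. The checksum consists of the power sums $\sum_i i^l M(i)$ over a field of characteristic two. These transform linearly when the row indices are shifted, so the verifier can follow a randomly shifted fold without any further proof.

\paragraph{A quasi-linear prover.}
We take $S$ machine steps as one basic step. It has a unique witness of size $\tO(S)$, so the whole computation has size $\tO(T)$, where a tableau would have size $TS$. The prover spends quasi-linear time on each table. The recursion has many nodes, but every sampling step shrinks the amount of computation under examination, and the total is a convergent series.

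\paragraph{Efficiency analysis.}
With the fixed choice $d\approx\lambda$, the recursion has about $4^{\log T/\log\lambda}$ nodes, and a checksum contains about $\lambda^2$ configurations. The product is at least about $2^{4\sqrt{\log T}}$ for every $\lambda$. But only the deep nodes are numerous, so shallow nodes can afford larger parameters. We give each call a \emph{budget} $B$ and set $\lambda\approx d\approx2^{B/2}$. Its children get budgets $B-1,B-2,\dots$, so each budget level costs the same in total. Budget $B$ then suffices for $2^{B^2/8}$ basic steps, compared with $2^{B^2/16}$ under fixed parameters.

\section{Preliminaries}

Logarithms are to base two, and $\tO$ hides factors polynomial in $\log T$. All protocols are public-coin, and soundness holds against unbounded provers.

\subsection{Machines and Step Systems}

A RAM with time $T$ and space $S$ has $S$ memory words of $O(\log T)$ bits and constantly many registers. Its instructions are computed by uniform circuits of size $\tO(1)$. The input is stored in memory, so $n\le S\le T$, and the bounds $S,T$ are known to both parties. A halted machine stays in its configuration. Multitape Turing machines are a special case. Our provers and verifiers are RAMs as well.

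\begin{definition}[Step System]
A \emph{step system of size $s$} over a field $\F$ is a map $G:(\F^s)^3\to\F^{O(s)}$ whose coordinates are polynomials of degree at most two with $O(1)$ monomials each. A \emph{path of length $t$} from $x$ to $y$ is a sequence $x=x_0,z_1,x_1,\dots,z_t,x_t=y$ with $G(x_{i-1},z_i,x_i)=0$ for all $i$. The system is \emph{unambiguous} if there is at most one such path for every $x,y,t$.
\end{definition}

\begin{lemma}\label{lem:ram}
Given a RAM with space $S$ and a field of characteristic two, one can construct in time $\tO(S)$ an unambiguous step system of size $\tO(S)$ with the following property. For each configuration $x$ there is exactly one pair $(z,y)$ with $G(x,z,y)=0$. This pair is computable in time $\tO(S)$, and $y$ is the configuration $S$ steps after $x$.
\end{lemma}

The proof is in Section~\ref{sec:ram}.

\paragraph{Global parameters.}
We will verify paths of length $2^A$, where $1\le A=O(\log T)$. Let $\mu$ be the least power of two with $\mu\ge64(A+1)$, and put $N=\mu^2$ and $\nu=\log N$. Let
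\[
\F=\F_2[Z]/(Z^{2\cdot3^k}+Z^{3^k}+1),
\]
where $k$ is least with $2\cdot3^k\ge\mu$. This polynomial is irreducible \cite{vL99}. So $\F$ is a field with $|\F|\ge2^\mu$, and its operations take time $\tO(1)$. For $m\le A$ we identify $\bin^m$ with the elements of degree less than $m$, so that XOR is addition.

\subsection{Tables, Claims, and the Sumcheck Protocol}

A \emph{table} of width $w$ is a map $X:\bin^m\to\F^w$ with $m\le A$. Its values are its \emph{rows}. The first coordinates of an index are its low-order bits. The multilinear extension of $X$ is
\[
\widetilde X(\rho)=\sum_{i\in\bin^m}\eq(\rho,i)X(i),\qquad
\eq(\rho,i)=\prod_l\bigl(\rho_li_l+(1-\rho_l)(1-i_l)\bigr).
\]
Distinct tables have extensions that agree at a random point with probability at most $m/|\F|$.

A \emph{linear claim} $(W,v)$ consists of a weight $W:\bin^m\to\F$ and a vector $v\in\F^w$. It is true for $X$ if $\sum_iW(i)X(i)=v$. An \emph{evaluation claim} $(\rho,v)$ is the special case $\widetilde X(\rho)=v$.

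In our sub-protocols the verifier never reads the table. It either rejects or outputs claims. We say that an execution \emph{refutes} $X$ if the verifier rejects or some output claim is false for $X$. A soundness guarantee may thus be applied to any table that is determined before the sub-protocol starts.

\begin{lemma}[Sumcheck \cite{LFKN92}]\label{lem:sum}
There are two protocols with $O(m+1)$ rounds that output one evaluation claim $(\rho,v)$, where $\rho$ consists of fresh coins of the verifier.
\begin{enumerate}
\item $\Merge$ takes a nonempty list of $\tO(1)$ linear claims. If all are true for $X$, the honest prover makes the output true for $X$. Otherwise $X$ is refuted except with probability $(2m+1)/|\F|$.
\item $\Zero$ applies to tables of width $3s$. If $G$ vanishes on every row of $X$, the honest prover makes the output true for $X$. Otherwise $X$ is refuted except with probability $4m/|\F|$.
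\end{enumerate}
The verifier takes time $\tO(w)$ and evaluates each $\widetilde W$ once. The prover takes time $\tO(2^mw)$ given $X$ and the values of the weights.
\end{lemma}

\begin{proof}
In $\Merge$ the verifier takes a random linear combination $(W,v')$ of the claims. If one claim is false, so is the combination, except with probability $1/|\F|$. The parties run the sumcheck protocol on $\sum_i\widetilde W(i)\widetilde X(i)=v'$, which has individual degree two.

In $\Zero$ the verifier picks $\theta\in\F^m$, and the parties run it on $\sum_i\eq(\theta,i)G(\widetilde X(i))=0$, which has individual degree three. If $G$ is nonzero on some row, this equation is false except with probability $m/|\F|$.

In both cases all coordinates use the same challenges, and the low-order variables are bound first. A false equation leads to a wrong final value of the summand, except with probability $2m/|\F|$ or $3m/|\F|$ respectively. The prover then sends $v=\widetilde X(\rho)$, and the verifier checks the final value using $v$. A wrong final value passes only with a wrong $v$. The prover halves its tables after each challenge, as in \cite{Tha13}.
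\end{proof}

\subsection{Checksums}

For a power of two $D$, let $\ck_D(X)=\bigl(\sum_i i^lX(i)\bigr)_{0\le l<D}$, with $0^0=1$.

\begin{fact}\label{fact:ck}
\leavevmode
\begin{enumerate}
\item Distinct tables with the same checksum differ in more than $D$ rows.
\item The checksum can be computed in time $\tO((2^m+D)w)$.
\item For each $b\in\F$ there is a linear involution, computable in time $\tO(Dw)$, that maps $\ck_D(X)$ to $\bigl(\sum_i(i+b)^lX(i)\bigr)_{l<D}$ for every $X$.
\end{enumerate}
\end{fact}

\begin{proof}
Any $D$ columns of the Vandermonde matrix are independent, which gives (1). The checksum lists the first $D$ coefficients of the power series $\sum_iX(i)/(1-iZ)$. Adding the fractions along a balanced tree and dividing once, with fast polynomial arithmetic \cite{vzGG13}, gives (2). For (3), note that $(i+b)^l=\prod_\beta(i^{2^\beta}+b^{2^\beta})$, where $\beta$ ranges over the positions of the ones in $l$. So the map is the tensor product of the $\log D$ involutions $\left(\begin{smallmatrix}1&0\\ b^{2^\beta}&1\end{smallmatrix}\right)$.
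\end{proof}

\subsection{Row Sampling}

Given $u\ge1$, set
\begin{equation}\label{eq:par}
e=u+\nu,\qquad D=2^e,\qquad d=D/(4\mu).
\end{equation}
For $m>e$, write indices as $(c,i)\in\bin^e\times\bin^{m-e}$. A \emph{sampler} is a map $\pi:\bin^\nu\times\bin^{m-e}\to\bin^m$ of the form
\[
\pi(\ell,i)=(c_\ell+\Lambda_\ell i,\ i),
\]
where $c_\ell\in\bin^e$ and each $\Lambda_\ell$ is $\F_2$-linear. The table $X\circ\pi$ has $2^{m-u}$ rows.

\begin{lemma}[Row Sampling]\label{lem:sample}
There is a protocol $\Sample$ that takes a checksum $\chi$ and an evaluation claim $(\rho,v)$, and outputs a sampler $\pi$ and $N$ evaluation claims. For every table $M$ with $2^m$ rows:
\begin{itemize}
\item \textbf{Completeness.} If $\ck_D(M)=\chi$ and $\widetilde M(\rho)=v$, the honest prover makes all output claims true for $M\circ\pi$.
\item \textbf{Soundness.} If every table satisfying both conditions differs from $M$ in at least $d$ rows, then $M\circ\pi$ is refuted except with probability $\exp(-\mu/8)$.
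\end{itemize}
The protocol has $\tO(1)$ rounds, verifier time $\tO(Dw)$, and prover time $\tO(2^mw)$.
\end{lemma}

We prove this in Appendix~\ref{app:sample}. Claims about the sampled table can be moved back to the original one, by a dynamic program of the kind used in \cite{HR18}.

\begin{fact}\label{fact:pull}
An evaluation claim about $X\circ\pi$ is equivalent to a linear claim $(W,v)$ about $X$. A value of $W$ can be computed in time $\tO(1)$, and a value of $\widetilde W$ in time $\tO(D)$.
\end{fact}

\begin{proof}
For the point $(\rho',\rho'')$, let $W(c,i)$ be the sum of $\eq(\rho',\ell)\eq(\rho'',i)$ over all $\ell$ with $c_\ell+\Lambda_\ell i=c$. Then
\[
\widetilde W(z',z'')=\sum_\ell\eq(\rho',\ell)\sum_c\eq(z',c)\sum_{i:\ c_\ell+\Lambda_\ell i=c}\eq(\rho'',i)\,\eq(z'',i).
\]
For each $\ell$, the $D$ innermost sums are computed by adding one bit of $i$ at a time, at a cost of $O(D)$ operations per bit.
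\end{proof}

\section{Doubly Efficient Proofs for Space-Bounded Computation}

\begin{theorem}[Formal Statement of Theorem~\ref{thm:inf}]\label{thm:main}
Let a language be decided by a RAM in time $T$ and space $S$, where $n\le S\le T$, and put $\Gamma=2^{\sqrt{8\log(T/S)}}$. For every integer $\sigma\ge1$, the language has a public-coin interactive proof with perfect completeness, soundness error $2^{-\sigma}$, and the following costs.
\begin{itemize}
\item The number of rounds is $\tO(\sigma\Gamma)$.
\item The verifier time and the total communication are $\tO(\sigma\Gamma S)$.
\item The prover time is $\tO(\sigma T)$.
\end{itemize}
The prover can alternatively be implemented in time $\tO(\sigma\Gamma^2T)$ and space $\tO(\Gamma S)$.
\end{theorem}

\begin{corollary}
If $T\le n^{c\log n}$, then for constant soundness error the prover runs in time $\tO(T)$ and the verifier in time $\tO(S\cdot n^{\sqrt{8c}})$. If $T=n^{o(\log n)}$, the verifier runs in time $S\cdot n^{o(1)}$.
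\end{corollary}

\subsection{Proofs for Unambiguous Paths}

The theorem follows from a statement that does not require determinism. In it, $\tO$ hides factors polynomial in $A+\log s$.

\begin{theorem}\label{thm:path}
Let $G$ be an unambiguous step system of size $s$ over $\F$. The statement ``there is a path of length $2^A$ from $x$ to $y$'' has an interactive proof with perfect completeness, soundness error $1/2$, $\tO(2^{\sqrt{8A}})$ rounds, and verifier time $\tO(2^{\sqrt{8A}}s)$. Given the path, the prover runs in time $\tO(2^As)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the system of Lemma~\ref{lem:ram} and $A=\max\{1,\lceil\log(T/S)\rceil\}$. Then $2^{\sqrt{8A}}=O(\Gamma)$ and $2^As=\tO(T)$. The prover computes the path from the initial configuration $x$ in time $\tO(T)$ and sends its endpoint $y$. The verifier checks that $y$ is an accepting configuration, and the parties run Theorem~\ref{thm:path} on $(x,y)$ a total of $\sigma$ times in sequence. If the input is not in the language, no accepting $y$ is the endpoint of such a path. The small-space prover is described in Section~\ref{sec:space}.
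\end{proof}

\section{The Protocol $\Batch$}

We now prove Theorem~\ref{thm:path}. We first define the tables on which the recursion acts, then give the protocol, and then analyze it.

\subsection{Our Construction}

An \emph{instance of height $a$} is a table $X:\bin^m\to\F^s\times\F^s$. A row $(x,y)$ is \emph{valid} if there is a path of length $2^a$ from $x$ to $y$. The instance is valid if all its rows are.

\begin{definition}[Expansion]
The table $\Ext(X)$ is obtained by expanding each row $(x,y)$ of $X$ as follows.
\begin{itemize}
\item If $a\ge1$, the expansion has a parameter $1\le h\le a$. The row becomes $(x_0,\dots,x_{2^h})$, where $x_0=x$, $x_{2^h}=y$, and $x_l$ is the state after $l\cdot2^{a-h}$ steps of the path.
\item If $a=0$, the row becomes $(x,z,y)$, where $G(x,z,y)=0$.
\end{itemize}
For an invalid row, the entries between $x$ and $y$ are set to zero.
\end{definition}

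Let $M$ be any table of this shape. We write $\bd(M)$ for the table of the first and last entries of its rows. If $a\ge1$, let $\Seg(M)$ be the instance of height $a-h$ with $2^{m+h}$ rows
\[
\Seg(M)(l,i)=\bigl(M(i)_l,\ M(i)_{l+1}\bigr),\qquad 0\le l<2^h .
\]
Call $M$ \emph{consistent} if $a\ge1$ and $\Seg(M)$ is valid, or if $a=0$ and $G$ vanishes on all its rows.

\begin{fact}\label{fact:unique}
If $X$ is valid, then $\Ext(X)$ is consistent. If $M$ is consistent and $\bd(M)=X$, then $X$ is valid and $M=\Ext(X)$.
\end{fact}

The second statement holds because the paths of the segments concatenate to a path, which is unique.

\begin{framed}
\noindent\textbf{Protocol $\Batch(a,m,B,j)$.}

\smallskip
\noindent\textbf{Prover's input:} an instance $X$ of height $a$ with $2^m$ rows.

\noindent\textbf{Common input:} a list $\cL$ of at most $N$ evaluation claims about $M=\Ext(X)$.

\noindent\textbf{Parameters:} $u=\lceil B/2\rceil$ if $a\ge1$, and $u=1$ if $a=0$; $h=\min\{u,a\}$; and $e,D,d$ as in \eqref{eq:par}.

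\noindent\textbf{Output:} one evaluation claim about $X$.
\begin{enumerate}
\item \textbf{Checksum.} If $m\le e$, the prover sends $M$. Otherwise it sends $\chi=\ck_D(M)$.

\item \textbf{Consistency.} If $a=0$, run $\Zero$ on $M$.

If $a\ge1$, run $\Batch(a-h,\,m+h,\,B-j-1,\,0)$ on $\Seg(M)$ with the empty list. Let its output be $((\rho',\rho''),v')$, with $\rho'\in\F^h$. The prover sends $v''=\widetilde M(\rho'')$, and the verifier checks that $v'=\sum_l\eq(\rho',l)\,(v''_l,v''_{l+1})$. The result is the claim $(\rho'',v'')$ about $M$.

\item \textbf{Merging.} Run $\Merge$ on $\cL$ and the claim from Step 2, obtaining $(\rho,v)$. The \emph{boundary claim} is the claim $(\rho,\bd(v))$ about $X$.

\item \textbf{Few rows.} If $m\le e$, the verifier checks $(\rho,v)$ against the table sent in Step 1, outputs the boundary claim, and stops.

\item \textbf{Many rows.} Run $\Sample$ on $\chi$ and $(\rho,v)$, obtaining $\pi$ and a list $\cL'$. Run $\Batch(a,\,m-u,\,B,\,j+1)$ on $X\circ\pi$ with the list $\cL'$. Convert its output to a linear claim about $X$ by Fact~\ref{fact:pull}. Run $\Merge$ on this claim and the boundary claim, and output the result.
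\end{enumerate}
\end{framed}

Step 5 keeps $a$ and $h$ fixed, and expansion acts on each row separately. Hence $\Ext(X\circ\pi)=M\circ\pi$, and $\cL'$ is a list of the required kind.

To prove Theorem~\ref{thm:path}, set $B_0=\lceil\sqrt{8A}\rceil$ and note that $B_0\le A+3$. The parties run $\Batch(A,0,B_0,0)$ on the single row $(x,y)$ with the empty list. For a table with one row, an evaluation claim states the row itself. The verifier accepts if this row is $(x,y)$.

\subsection{Analysis of Our Construction}

We refer to each invocation of $\Batch$ as a \emph{stage}. A \emph{call} consists of a stage with $j=0$ and the stages that follow it through Step 5. Its \emph{budget} is $B$, and its \emph{children} are the calls that its stages start in Step 2. Calls of height zero ignore their budget and have no children.

\subsubsection{Completeness and parameter selection}

If $X$ is valid and $\cL$ is true for $\Ext(X)$, the honest prover passes every check and makes the output true for $X$. This follows by induction from Fact~\ref{fact:unique} and the completeness of the sub-protocols. We must also check that the budget never runs out.

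\begin{lemma}\label{lem:tree}
Every stage has $a+m\le A$, and every call of positive height has $B\ge1$. At most $2^{B_0-B}$ calls of positive height have budget $B$. There are at most $(A+1)(A+2)2^{B_0}$ stages.
\end{lemma}

\begin{proof}
Step 2 preserves $a+m$ and Step 5 decreases it. In particular, a call has at most $A+1$ stages.

Let $\Phi(B)=\sum_{\beta=1}^B\lceil\beta/2\rceil$. We show that every call of positive height starts with $B\ge1$ and $2a+m\le\Phi(B)$. This holds for the first call, because $\Phi(B_0)\ge B_0^2/4\ge2A$. Suppose it holds for a call with parameters $(a,m,B)$, and that the child of its stage $j$ has positive height. Then $h=u$, and the child has parameters $a'=a-u$ and $m'=m-ju+u$. Therefore
\[
0<2a'+m'\le\Phi(B)-(j+1)u .
\]
Each term of $\Phi(B)$ is at most $u$. It follows that $j+1<B$ and that the right side is at most $\Phi(B-j-1)$, as required.

The children of a call have distinct budgets smaller than its own. So a call of positive height is determined by a decreasing sequence of budgets from $B_0$ to $B$, and there are at most $2^{B_0-B}$ such sequences. Summing over $B\ge1$ gives fewer than $2^{B_0}$ calls of positive height. Each of their stages starts at most one call of height zero, which gives the last bound.
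\end{proof}

\subsubsection{Soundness}

Let $\varepsilon=2\exp(-\mu/8)$.

\begin{lemma}\label{lem:sound}
Suppose that $X$ is invalid or that some claim in $\cL$ is false for $\Ext(X)$. Then $\Batch$ refutes $X$ except with probability $q\varepsilon$, where $q$ counts the current stage and all stages nested in it.
\end{lemma}

\begin{proof}
We use induction on $q$. Let $M=\Ext(X)$. The prover's first message defines at most one \emph{candidate} $M^*$. If $m\le e$, the candidate is the table it sends. Otherwise the candidate is a table with checksum $\chi$ that differs from $M$ in fewer than $d$ rows, if one exists. It is unique by Fact~\ref{fact:ck}, since $2d\le D$.

\begin{claim}\label{clm:cand}
Suppose the candidate exists. Except with probability $(6m+1)/|\F|$ plus the error of the child, one of the following holds after Step 3: the verifier has rejected, the boundary claim is false for $X$, or $(\rho,v)$ is false for $M^*$.
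\end{claim}

\begin{proof}
The candidate is fixed before Step 2 begins. There are three cases.

\emph{Case 1: $\bd(M^*)\ne X$.} The point $\rho$ is fresh, so the extensions of these two tables differ at $\rho$ except with probability $m/|\F|$. The value $\bd(v)$ cannot agree with both.

\emph{Case 2: $M^*$ is not consistent.} If $a=0$, then $\Zero$ refutes $M^*$ except with probability $4m/|\F|$. If $a\ge1$, then $\Seg(M^*)$ is invalid, and by induction the child refutes it except with the child's error. In that event the value $v''=\widetilde{M^*}(\rho'')$ would fail the check in Step 2. So for either value of $a$, Step 2 refutes $M^*$. Then $\Merge$ refutes $M^*$ except with probability $(2m+1)/|\F|$.

\emph{Case 3: $M^*$ is consistent and $\bd(M^*)=X$.} By Fact~\ref{fact:unique}, $X$ is valid and $M^*=M$. By hypothesis, some claim in $\cL$ is then false for $M^*$. Again $\Merge$ refutes $M^*$ except with probability $(2m+1)/|\F|$.
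\end{proof}

Assume that the exceptional event does not occur and that the verifier has not rejected. If $m\le e$, the candidate exists. So either the check in Step 4 fails or the output is false for $X$.

Now let $m>e$, and suppose first that the boundary claim is true for $X$. Then the candidate does not exist or violates $(\rho,v)$. Hence every table satisfying both $\chi$ and $(\rho,v)$ differs from $M$ in at least $d$ rows. By Lemma~\ref{lem:sample}, $\Sample$ refutes $M\circ\pi=\Ext(X\circ\pi)$ except with probability $\exp(-\mu/8)$. By induction, the next stage then refutes $X\circ\pi$ except with its own error.

Thus, whether or not the boundary claim is true, the verifier rejects or one of the two claims entering the last $\Merge$ is false for $X$. This $\Merge$ refutes $X$ except with probability $(2m+1)/|\F|$. Apart from the errors of the two recursive invocations, we have lost at most $(8m+2)/|\F|+\exp(-\mu/8)\le\varepsilon$.
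\end{proof}

By Lemmas~\ref{lem:tree} and~\ref{lem:sound}, the soundness error of the whole protocol is at most
\[
(A+1)(A+2)\,2^{A+3}\cdot2\exp(-8(A+1))<1/2 .
\]

\subsubsection{Complexities}

The rows of $M$ have width $w=O(2^hs)$. Excluding its recursive invocations, a stage has $\tO(1)$ rounds and takes verifier time $\tO(Dw)$. This follows from Lemmas~\ref{lem:sum} and~\ref{lem:sample} and Fact~\ref{fact:pull}. In Step 4 we use that the table sent has at most $D$ rows.

\paragraph{Rounds and verifier time.}
By Lemma~\ref{lem:tree} there are $\tO(2^{B_0})$ rounds. A stage of height zero costs the verifier $\tO(s)$. A stage of positive height and budget $B$ costs $\tO(2^{2u}s)=\tO(2^Bs)$. The total is
\[
\tO(2^{B_0}s)+\sum_{B=1}^{B_0}2^{B_0-B}\cdot\tO(2^Bs)=\tO(2^{\sqrt{8A}}s).
\]

\paragraph{Prover time.}
In an honest execution, every row of every instance is a pair of states on the given path. The prover keeps the position of each row on the path and reads $M$ from memory. Apart from repeating the verifier's work, it spends time $\tO(2^mw)\le\tO(2^{a+m}s)$ on a stage.

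Call $2^{a+m}$ the \emph{load} of a stage, and let the load of a call be that of its first stage. Stage $j$ of a call has $2^{-ju}$ times the load of the call, and the child of a stage has the same load as that stage. Define the increasing sequence
\[
r(0)=2,\qquad r(B)=\frac{1+r(B-1)}{1-2^{-\lceil B/2\rceil}} .
\]
The stages of a call of height zero have total load at most $r(0)$ times the load of the call. By induction and a geometric sum over $j$, all stages in and below a call of positive height and budget $B$ have total load at most $r(B)$ times the load of the call.

The product $\prod_{B\ge1}(1-2^{-\lceil B/2\rceil})^{-1}$ converges, so $r(B_0)=O(B_0)$. The first call has load $2^A$, and the verifier's work is $\tO(2^As)$ because $B_0\le A+3$. So the prover runs in time $\tO(2^As)$. This proves Theorem~\ref{thm:path}.

\subsubsection{A prover with small space}\label{sec:space}

For a RAM, the prover need not store the path. Suppose the rows of $X$ arrive in order. The rows of $\Ext(X)$, and hence of $\Seg(\Ext(X))$, are produced in order by running the machine from the first entry of each row. This takes time $\tO(2^{a+m}s)\le\tO(T)$. The rows of $X\circ\pi$ are produced in order with a buffer of $D$ rows. At most $2A+1$ stages are active at once. So a pass over any current table takes time $\tO(T)$ and space $\tO(\Gamma S)$.

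Each message needs only one pass. A sumcheck message is a sum over blocks of consecutive rows, because the low-order variables are bound first. Each term depends on two linear combinations of the rows of its block, and of the weights. Every other message consists of $O(D)$ linear combinations of the rows, with coefficients computable in time $\tO(1)$. A message therefore takes time $\tO(\Gamma T)$ and space $\tO(\Gamma S)$, and there are $\tO(\Gamma)$ messages in each repetition. This completes the proof of Theorem~\ref{thm:main}.

\subsection{Construction of the Step System}\label{sec:ram}

\begin{proof}[Proof of Lemma~\ref{lem:ram}]
We may assume that each machine step reads one cell and then writes to the same cell, and that every bit string of the right length is a configuration.

Consider a Boolean circuit whose inputs are $x$, $y$, and the $S$ values read. From these it computes the registers at each step, and a record (address, time, value read, value written) for each step. For every address it adds a record at time $0$ that writes the content of the cell in $x$, and a record at time $S+1$ that reads its content in $y$. It sorts the records by address and time with Batcher's network \cite{Bat68}. It accepts if every record of positive time reads what its predecessor wrote, and the final registers agree with $y$.

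The circuit has size $\tO(S)$. By induction on time, for each $x$ it accepts exactly one choice of the other inputs, namely the true one.

Let $z$ consist of the values read and the values of all gates. Let $G$ contain the equation $b^2=b$ for each input bit, one quadratic equation for each gate, and an equation setting the output to $1$. Pad $x,z,y$ to a common length with coordinates constrained to be zero. Then each $x\in\F^s$ admits at most one pair $(z,y)$, so the system is unambiguous.
\end{proof}

\appendix

\section{The Row Sampling Protocol}\label{app:sample}

We prove Lemma~\ref{lem:sample}. The protocol consists of $N$ trials, run one after another on the same input $\chi,(\rho,v)$. Trial $\ell$ produces the map $\pi(\ell,\cdot)$ and one claim.

\subsection{Sketches}

For $0\le r\le m-e$, the \emph{sketch} of a table $Y$ on $\bin^{e+r}$ is
\[
\sk(Y)=\Bigl(\ck_D(Y),\ \bigl(\widetilde Y(c,\rho_{e+1},\dots,\rho_{e+r})\bigr)_{c\in\bin^e}\Bigr)\in(\F^w)^{2D}.
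\]
For $r\ge1$, let $Y_0,Y_1$ be the halves of $Y$ according to the last index bit. For $b\in\bin^e$, let $Y^b(c,i)=Y(c+b,i)$. By Fact~\ref{fact:ck}(3) and multilinearity, there are linear maps $J$ and $\Sh_b$, computable in time $\tO(Dw)$, such that
\[
\sk(Y)=J(\sk(Y_0),\sk(Y_1)),\qquad \sk(Y^b)=\Sh_b(\sk(Y)).
\]
The map $\Sh_b$ is an involution.

\subsection{One Trial}

The verifier keeps a claimed sketch $\zeta$ of a table $Y$, which is initially $M$.
\begin{enumerate}
\item The prover sends $v_c=\widetilde M(c,\rho_{e+1},\dots,\rho_m)$ for all $c\in\bin^e$. The verifier checks that $\sum_c\eq((\rho_1,\dots,\rho_e),c)\,v_c=v$ and sets $\zeta=(\chi,(v_c)_c)$.

\item For $r=m-e,\dots,1$, the prover sends $\zeta_0=\sk(Y_0)$ and $\zeta_1=\sk(Y_1)$. The verifier checks that $J(\zeta_0,\zeta_1)=\zeta$ and sends random $b_r\in\bin^e$ and $\alpha_r\in\F$. The new values are
\[
\zeta\leftarrow(1-\alpha_r)\zeta_0+\alpha_r\Sh_{b_r}(\zeta_1),\qquad
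Y\leftarrow(1-\alpha_r)Y_0+\alpha_rY_1^{b_r}.
\]

\item Now $\zeta=(\chi',(y_c)_c)$. The verifier checks that $\chi'$ is the checksum of the table $c\mapsto y_c$. It sends a random $c_\ell\in\bin^e$, sets $\Lambda_\ell i=\sum_ri_rb_r$, and outputs the claim $((\ell,\alpha),y_{c_\ell})$, where $\alpha=(\alpha_1,\dots,\alpha_{m-e})$.
\end{enumerate}

The final table is $Y(c)=\sum_i\eq(\alpha,i)M(c+\Lambda_\ell i,i)$. So the output claim is true for $M\circ\pi$ exactly when $y_{c_\ell}=Y(c_\ell)$. Completeness follows, because the honest prover maintains $\zeta=\sk(Y)$. The time bounds follow from Fact~\ref{fact:ck}.

\subsection{Soundness}

An \emph{explanation} of $\delta\in(\F^w)^{2D}$ is a table $E$, on the index set under consideration, with $\sk(E)=\delta$. Its \emph{support} is the set of its nonzero rows. Let $\wt(\delta)$ be the least size of such a support. Let $\jw(\delta,\delta')$ be the least size of the union of the supports of an explanation of $\delta$ and one of $\delta'$. We replace either quantity by $d$ if it is larger than $d$ or undefined.

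We track the potential $P=\wt(\zeta-\sk(Y))$, and set $P=d$ once the verifier has rejected. After Step 1 we have $P=d$. Indeed, if $E$ explains $\zeta-\sk(M)$, then $M+E$ satisfies both $\chi$ and $(\rho,v)$.

Consider an iteration of Step 2 in which the check passes. Put $\delta_0=\zeta_0-\sk(Y_0)$ and $\delta_1=\zeta_1-\sk(Y_1)$. Explanations of $\delta_0$ and $\delta_1$ concatenate to an explanation of $\zeta-\sk(Y)$, so $P\le\wt(\delta_0)+\wt(\delta_1)$. The new potential is $\wt((1-\alpha_r)\delta_0+\alpha_r\Sh_{b_r}\delta_1)$.

\begin{claim}\label{clm:shift}
$\mathbb{E}_b[\jw(\delta_0,\Sh_b\delta_1)]\ge P-d^2/D$.
\end{claim}

\begin{proof}
The map $\Sh_b$ preserves $\wt$. So if $\wt(\delta_0)=d$ or $\wt(\delta_1)=d$, the left side is $d$. Otherwise, by Fact~\ref{fact:ck}(1), each of $\delta_0,\delta_1$ has exactly one explanation with support smaller than $d$. Call these supports $U_0$ and $U_1$. Then
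\[
\jw(\delta_0,\Sh_b\delta_1)=\min\{d,\ |U_0\cup(U_1+b)|\}\ge P-|U_0\cap(U_1+b)|.
\]
Each of the at most $d^2$ pairs in $U_0\times U_1$ collides with probability at most $1/D$.
\end{proof}

\begin{claim}\label{clm:gap}
For all $\delta,\delta'$, at most $d$ values $\alpha\in\F$ satisfy $\wt((1-\alpha)\delta+\alpha\delta')<\jw(\delta,\delta')$.
\end{claim}

\begin{proof}
Let $H$ be the set of these values, and put $g=\jw(\delta,\delta')-1<d$. We may assume $|H|\ge2$. For $\alpha\in H$, let $E_\alpha$ be an explanation of $(1-\alpha)\delta+\alpha\delta'$ with support of size at most $g$. Interpolating between two of these gives explanations $E,E'$ of $\delta,\delta'$. The union $U$ of their supports satisfies $g+1\le|U|\le2g$.

For $\alpha\in H$, the tables $(1-\alpha)E+\alpha E'$ and $E_\alpha$ have the same checksum and differ in at most $3g\le D$ rows. So they are equal, and at least $|U|-g$ rows of $U$ vanish in $(1-\alpha)E+\alpha E'$. A given row of $U$ vanishes for at most one $\alpha$. Hence $|H|\le|U|/(|U|-g)\le g+1\le d$.
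\end{proof}

By the two claims, an iteration lowers the expected potential by at most $d^2/D+d^2/|\F|\le2d^2/D$. There are at most $\mu$ iterations, so at the end
\[
\mathbb{E}[P]\ge d-2\mu d^2/D=d/2 .
\]
If the last check passes, $\zeta$ is the sketch of the table $c\mapsto y_c$. Then $y_c\ne Y(c)$ for at least $P$ values of $c$. So the trial ends in rejection or a false claim with probability at least $d/(2D)=1/(8\mu)$, whatever happened in earlier trials. All $N=\mu^2$ trials miss with probability at most $\exp(-\mu/8)$. This proves Lemma~\ref{lem:sample}.

\section{A Limit on Linear Protocols}\label{app:lb}

In $\Batch$, every message outside the sumchecks is a linear function of the path, with coefficients determined by the verifier's coins. $\Merge$ turns such claims into another one. $\Zero$ tests a linear combination of step equations and also ends in such a claim. A prover can therefore cheat if it always has some sequence of states that agrees with its earlier answers and passes the current test. The following game abstracts this situation. In this appendix $\F$ is an arbitrary finite field.

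\subsection{The Game}

An instance consists of maps $f_1,\dots,f_T:\F\to\F$ and elements $x,y\in\F$. It is \emph{false} if $f_T\circ\dots\circ f_1(x)\ne y$. A \emph{tableau} is a vector $\tau\in\F^T$ with $\tau_T=y$, and we put $\tau_0=x$. Its \emph{residual} is the vector $(\tau_t-f_t(\tau_{t-1}))_{t\le T}$.

Independently of the instance, the verifier draws a list of \emph{tests} and a list of \emph{queries} for each of $R$ rounds. These are linear forms on $\F^T$. There are at most $C$ of them in total, and $R\le C$.

In round $r$ the prover sees the tests of that round and the queries of earlier rounds. It must name a tableau $\tau^{(r)}$ such that:
\begin{itemize}
\item every test of round $r$ vanishes on the residual of $\tau^{(r)}$;
\item every query of a round $r'<r$ has the same value on $\tau^{(r)}$ and $\tau^{(r')}$.
\end{itemize}
The prover wins if it does so in every round.

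\begin{theorem}[Formal Statement of Theorem~\ref{thm:inf-lb}]\label{thm:lb}
Let $|\F|>10C^2$, $K=1000C^6$, and $L=\lfloor\log T/\log K\rfloor$. If $R<2^{L-1}$, there are a distribution on false instances and a prover that wins with probability greater than $1/2$ against every verifier.
\end{theorem}

A sound verifier thus has $C\ge R\ge2^{L-1}$, which gives $\log C=\Omega(\sqrt{\log T})$. The hard instances below are easy for a verifier whose coefficients may depend on the maps $f_t$. The theorem says nothing about such verifiers, or about nonlinear queries.

\subsection{A Spanning Lemma}

\begin{lemma}\label{lem:span}
Let $U_1,\dots,U_K\subseteq\F^C$ be subspaces, each given with a spanning set. There are a subspace $V$, a set $I\subseteq\{2,\dots,K-1\}$ of indices at pairwise distance at least $3$, and a vector $p_i$ from the spanning set of $U_i$ for each $i\in I$, such that:
\begin{enumerate}
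\item the vectors $p_i$ form a basis of $V$;
\item $U_{i-1}+U_i+U_{i+1}\subseteq V$ for all $i\in I$;
\item $U_i\subseteq V$ for all but at most $21C^3$ indices $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $V=\F^C$. Call $i$ \emph{outside} if $i\in\{0,K+1\}$ or $U_i\not\subseteq V$. Call it \emph{deep} if none of $i-1,i,i+1$ is outside. Choose a maximal set $I$ of deep indices at pairwise distance at least $3$ with independent vectors $p_i$. If these span $V$, stop. Otherwise replace $V$ by their span and repeat. There are at most $C$ replacements.

By maximality, a deep index at distance at least $3$ from $I$ is not outside after the replacement. So a newly outside index is either adjacent to a previously outside one, or among the at most $5C$ indices within distance $2$ of $I$. At the end, all outside indices lie within distance $C$ of a set of size at most $5C^2+2$. Their number is at most $(5C^2+2)(2C+1)\le21C^3$.
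\end{proof}

\subsection{Proof of Theorem~\ref{thm:lb}}

Let $g_0=1$, and let $g_1,\dots,g_T$ be independent uniform nonzero field elements. Take $f_t(\xi)=\xi g_t/g_{t-1}$, $x=1$, and $y=0$. This instance is false. Write $\tau_t=g_t\eta_t$, so that the residual at $t$ is $g_t(\eta_t-\eta_{t-1})$.

The prover keeps a set of \emph{marks} that includes every $t$ with $\eta_t\ne\eta_{t-1}$. Initially $\eta$ drops from $1$ to $0$ at a uniform position in $\{1,\dots,K^L\}$, which is the only mark. A \emph{$j$-block} is one of the consecutive intervals of length $K^j$ that partition this range.

In a given round, let $q_t\in\F^C$ list the $t$-th coefficients of the earlier queries. Let $w_t\in\F^C$ list those of the current tests, in different coordinates. A \emph{bump} on $[p,p')$ adds $1$ to $\eta$ on this interval. It changes the queries by $\sum_{p\le t<p'}g_tq_t$, and the tests by $g_pw_p-g_{p'}w_{p'}$. The prover uses two operations, each with a level $j$.

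\paragraph{Selecting a basis.}
Both operations assign a subspace to each $j$-block and apply Lemma~\ref{lem:span} to the $K$ subspaces within each $(j+1)$-block. The exceptions in item 3 of the lemma are the \emph{bad} $j$-blocks. They depend only on the verifier's lists. Let $V^*$ be the sum of the spaces $V$ over the $(j+1)$-blocks that contain marks. Among their vectors $p_i$, \emph{select} a basis of $V^*$.

\paragraph{A move, of level $1\le j<L$.}
The subspace of a $j$-block is spanned by its vectors $q_t$. In each $j$-block containing marks, replace them by one uniform mark, and let the net change of $\eta$ across the block occur there. This alters $\eta$ only inside these blocks. If none of them is bad, the queries change by a vector in $V^*$.

For each selected vector, take a bump from a uniform position in the preceding $j$-block to a uniform position in the following one, and mark both ends. The effects of these bumps on the queries lie in $V^*$. If they span $V^*$, a linear combination of the bumps restores all queries.

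\paragraph{A repair, of level $0$.}
The subspace of position $t$ is spanned by $q_t+w_t$ and $w_t$. If no mark is bad, the vector of test values $\sum_tg_t(\eta_t-\eta_{t-1})w_t$ lies in $V^*$.

For a selected vector $q_t+w_t$ take the bump on $[t,t+1)$, and for a selected vector $w_t$ take the bump on $[t-1,t)$. Mark the ends. The joint effects on queries and tests are
\[
g_t(q_t+w_t)-g_{t+1}w_{t+1}\qquad\text{and}\qquad g_{t-1}(q_{t-1}+w_{t-1})-g_tw_t,
\]
respectively. They lie in $V^*$. If they span it, a linear combination of the bumps makes all tests vanish without changing any query.

\paragraph{The strategy.}
In round $r$, let $2^{j-1}$ be the largest power of two dividing $r$. Since $R<2^{L-1}$, we have $j<L$. The prover makes a move of level $j$, then a repair, and names the resulting tableau. We regard the initial choice as a move of level $L$ in round $0$.

The marks and the bumps evolve independently of $g$, whether or not the operations succeed. Each round adds at most $4C$ marks, so there are never more than $5C^2$. An operation can fail in two ways.

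\emph{The effects do not span $V^*$.} Different bumps involve disjoint sets of variables $g_t$. In the effect of each bump, some variable has the corresponding selected vector as its coefficient, up to sign. So the determinant of the effects, in a basis of $V^*$, is a nonzero polynomial in $g$ of degree at most $C$. It vanishes with probability at most $C/(|\F|-1)$.

\emph{A marked block is bad.} Consider an operation of level $j$, and the most recent move of level greater than $j$. For a repair, this is the move just made. For a move in round $r$, it is the move of round $r-2^{j-1}$, and all operations in between have level less than $j$.

An operation of level $j'$ creates marks only in $(j'+1)$-blocks that already contain marks. So every $j$-block marked now was marked just after that earlier move. That move placed each mark uniformly in a block of level greater than $j$, independently of the verifier's lists given that block. Each of its marks therefore lies in a currently bad $j$-block with probability at most $21C^3/K$.

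There are $2R\le2C$ operations. The probability that one of them fails is at most
\[
2C\left(\frac{C}{|\F|-1}+\frac{5C^2\cdot21C^3}{K}\right)\le0.2+0.21<\frac12 .
\]
This proves Theorem~\ref{thm:lb}.

\end{document}
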